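\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\bk}{\mathbf k}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sv}{\mathsf v}
\newcommand{\sR}{\mathsf R}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\init}{in}

\title[Manin's conjecture for Campana curves]{Manin's conjecture for Campana curves with general hypersurface boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

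\begin{document}

\begin{abstract}
Let $D\subset\bP^n$ be a general hypersurface of degree $d$. We prove log Manin's conjecture for Campana points on $(\bP^n,(1-\frac1m)D)$ over $\bF_q(t)$, for $q$ large, whenever the Fano index of the pair is at least $C_m\sqrt n$. This covers all but $O_m(\sqrt n)$ of the log Fano degrees, and it includes boundaries of general type. No thin set is removed, the error term saves a power, and the leading constant is the sum over the Campana Brauer group predicted in \cite{CLTBT}.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Manin's conjecture describes the number of rational points of bounded height on a Fano variety in terms of its geometry (\cite{FMT,BM,Pey}). Its logarithmic version, due to Pieropan, Smeets, Tanimoto and V\'arilly-Alvarado (\cite{PSTVA}), concerns Campana points on a log Fano orbifold. These are the rational points which meet the boundary with at least a prescribed multiplicity wherever they meet it. The leading constant was later corrected by Chow, Loughran, Takloo-Bighash and Tanimoto (\cite{CLTBT}), who expect a possibly infinite sum of Euler products indexed by Brauer classes.

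The most basic orbifold is projective space with a smooth hypersurface $D=\{F=0\}$ of multiplicity $m$. Here the conjecture predicts how often a form $F$ takes $m$-full values. The pair is log Fano for $\deg F<\frac m{m-1}(n+1)$, so the boundary may well be of general type. There is no group action to exploit, and in the upper part of this range there are far too few variables for the circle method.

In this paper we prove the conjecture over $\bF_q(t)$, for $q$ large and $F$ general, in asymptotically the whole log Fano range.

\subsection{Main results}

\subsubsection*{Campana rational curves}
Fix $m,d\geq2$. Let $F$ be a nonsingular form of degree $d$ in $n+1$ variables over $\bF_q$, with zero locus $D\subset\bP^n$. The log anticanonical class of $(\bP^n,(1-\frac1m)D)$ has degree
\[
\iota=n+1-\Big(1-\frac1m\Big)d.
\]

\begin{defi}
A morphism $f:\bP^1\to\bP^n$ with image not contained in $D$ is a \emph{Campana curve} if all multiplicities of the divisor $f^*D$ are at least $m$. We write $\mathsf N(e)$ for the number of Campana curves of degree $e$ defined over $\bF_q$.
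\end{defi}

Thus $\mathsf N(e)$ counts Campana points over $\bF_q(t)$ of log anticanonical height $q^{\iota e}$.

\begin{theo}[Theorems~\ref{theo:main} and~\ref{theo:constant}]\label{theo:intro}
For each $m\geq2$ there is a constant $C_m$ with the following property. Suppose that $\iota\geq C_m\sqrt n$. Then there are a nonzero integer polynomial $P$ in the coefficients of $F$ and constants $q_0,\eta>0$, depending only on $m,n,d$, such that for $q\geq q_0$ and $P(F)\neq0$ we have
\[
\mathsf N(e)=\big(\mathsf c_e+O(q^{-\eta e})\big)\,q^{\iota e}\qquad(e\to\infty).
\]
The constant $\mathsf c_e$ is positive and depends on $e$ only modulo $m$. Its average is
\[
\frac1m\sum_{e\bmod m}\mathsf c_e=\frac{q^{n+1}}{m(q-1)}\sum_{\chi}\prod_p\tau_p(\chi).
\]
Here $\chi$ runs over all Hecke characters of $\bF_q(t)$ of order dividing $\gcd(m,d)$, and $\tau_p(\chi)$ is the twisted local Tamagawa volume \eqref{eq:tau}.
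\end{theo}

This is the function field form of \cite[Conjecture 1.1]{PSTVA} with the constant of \cite[Conjecture 8.3]{CLTBT}. For $m=2$ it counts the squareful values of a general form of any degree up to $2n-O(\sqrt n)$, while the log Fano range ends at $2n+1$. The condition $P(F)\neq0$ excludes finitely many characteristics, and in the others it holds for a proportion $1-O(1/q)$ of all forms. We do not treat the remaining $O_m(\sqrt n)$ degrees, special $F$, or small $q$.

\subsubsection*{A uniform Hardy--Littlewood formula}
Every $m$-full binary form is a product $ay^m$, where $a$ typically has small degree. The main step is an asymptotic formula for each $a$.

\begin{theo}[Theorem~\ref{theo:HL}]\label{theo:HLintro}
Under the same hypotheses there is a $\delta>0$ such that the primitive solutions of $F(x)=ay^m$ with $x$ of degree $e$ satisfy the Hardy--Littlewood formula with a power saving, uniformly for $m$-full $a$ of degree at most $\delta e$.
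\end{theo}

Square-root cancellation on the minor arcs would give such a formula only for $\iota>d$. For $m=2$ this means $d<\frac23(n+1)$.

\subsubsection*{The method of proof}
We describe curves by homogeneous coordinates, allow base points, and remove them by a sieve. There are two main ingredients.

The first is a dimension estimate: curves which fail to be free by a linear margin have codimension linear in the degree, in every large characteristic. We degenerate a curve of large degree into a chain of blocks of one fixed degree, and we study the blocks by an incidence correspondence.

The second is that the conditions of having no base point at different places are cohomologically independent in a linear range of degrees. To prove this we build the sheaf encoding one such condition out of sheaves pulled back from jet schemes, using Drinfeld's local models (\cite{Dri}). The sieve then produces the Euler product, and Fourier inversion turns the sum over $a$ into a sum over Brauer classes.

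\subsection{History}

\subsubsection*{Campana points}
Over number fields the conjectured order of growth is known for several classes of orbifolds with a group action (\cite{PSTVA,SS,CLTBT}), and for norm forms see \cite{Str}. The circle method applies to certain arrangements of hyperplanes (\cite{VV,BY,Shu}). For recent results on weak approximation see \cite{Wei}. Over function fields, split toric orbifolds were treated motivically by Faisant (\cite{Fai}) and over $\bF_q(t)$ by Chen, Lehmann and Tanimoto (\cite{CLT}). We take from \cite{CLT} the averaging over the degree and the normalization of the constant.

\subsubsection*{Forms over function fields}
The circle method of \cite{Lee,BS} needs a number of variables exponential in $d$. For large $q$, Hase-Liu reduced this to $n+1>2d(d-1)$ for all nonsingular forms (\cite{HL1}). Building on Sawin's work \cite{Saw}, he reached the square-root barrier $n+1>2d$ in Waring's problem (\cite{HL2}). Degeneration by convex weights also appears in \cite{HL1}, and we use an estimate from that paper when $d$ is bounded.

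On the geometric side, rational curves on general Fano hypersurfaces were studied in \cite{HRS,RY}, and the codimension of non-free curves in characteristic $0$ in \cite{LRT}. The idea of combining a sieve in cohomology with exponential bounds for Betti numbers is used for quartic del Pezzo surfaces in \cite{DLTT}.

\section{Preliminaries}

\noindent{\bf Notation}: We put $N=n+1$ and $\theta=1-\frac1m$, so that $\iota=N-\theta d$. We fix a sufficiently large $C\geq m$ and assume throughout that
\begin{equation}\label{eq:hyp}
\iota\geq10C\sqrt N.
\end{equation}
In particular $N\geq\iota\geq100C^2$ and $d<2N$. The field $\bk$ is algebraically closed with $md\in\bk^\times$, and $\nabla F$ vanishes only at the origin. ``Large $e$'' means large in terms of $m,n,d$.

We identify $S_e=H^0(\bP^1,\mathcal O(e))$ with the polynomials in $t$ of degree at most $e$, and we set $V_e=S_e^N$. A vector $x\in V_e$ is \emph{primitive} if it vanishes nowhere on $\bP^1$. Any $x\neq0$ is a product $Bz$ of a form $B$ and a primitive $z$. We put $b(x)=\deg B$ and $b(0)=e$. The number of distinct roots in $\bP^1$ of a nonzero form $f$ is $\nu(f)$, and $f$ is \emph{$m$-full} if they all have multiplicity at least $m$.

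\subsection{The spaces of solutions}\label{ss:spaces}
Let $a$ be a nonzero form with $e_0=(de-\deg a)/m\in\mathbb Z_{\geq0}$. We define
\[
Z(e,a)=\{(x,y)\in V_e\times S_{e_0}\mid F(x)=ay^m\},
\]
and we let $M(e,a)$ be the open subset where $x$ is primitive. The number of variables minus the number of equations is
\[
\sv(e,a)=\iota e+N-(\deg a)/m.
\]
For $X=(x,y)\in Z(e,a)$ with $x\neq0$, let $K_X$ be the kernel of
\[
(\nabla F(x),-may^{m-1}):\mathcal O(e)^N\oplus\mathcal O(e_0)\to\mathcal O(de),
\]
and let $\mu_{\min}(X)$ be the least degree of a summand of $K_X$. If $x$ is primitive and $\mu_{\min}(X)\geq-1$, then $Z(e,a)$ is smooth of dimension $\sv(e,a)$ at $X$.

Let $B$ be a form of degree $b\leq\min(e,e_0/d)$. Let $B'$ be a form of least degree with $B^d\mid aB'^m$, so that $\deg B'\leq db$, and put $a_B=aB'^m/B^d$. The map $(z,w)\mapsto X=(Bz,B'w)$ identifies $Z(e-b,a_B)$ with the locus $\{B\mid x\}$, up to nilpotents. Since $K_{(z,w)}\supset K_X(-B-B')$, we have
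\begin{equation}\label{eq:divide}
\mu_{\min}(z,w)\geq\mu_{\min}(X)-(d+1)b.
\end{equation}

\subsection{Depth}
We use constructible complexes of $\Ql$-sheaves, and all functors are derived. We say that $\mathcal F$ has \emph{depth at least $c$} if $\mathcal F\in{}^pD^{\geq c}$. The following facts are standard; see \cite[\S\S2.2, 4.1, 4.2]{BBD}, and \cite{Spr} for the last one.
\begin{enumerate}
\item[(P1)] For a locally closed immersion $j$, the functors $j_*$ and $j^!$ do not lower depth. Lower bounds for depth add under $\boxtimes$.
\item[(P2)] Pullback along $W\to W'$ raises depth by at least $i-j$ if $W$ is cut out in $W'\times\bA^i$ by $j$ equations. It raises depth by at least $\dim W-\dim W'$ if both schemes are smooth and equidimensional.
\item[(P3)] A complex of depth at least $c$ whose support has dimension at most $h$ lies in $D^{\geq c-h}$.
\item[(P4)] If $(\phi,\phi'):W\to\cD\times\cD'$ is smooth, then $\phi^*$ commutes with $j_*$ and $j^!$ for locally closed immersions $j$ into $\cD$. Moreover $j_*\Ql\boxtimes j'_*\Ql=(j\times j')_*\Ql$.
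\item[(P5)] If $\mathbb G_m$ contracts an affine scheme $W$ to a point $o$, and $j:U\to W$ is an invariant open subset, then $(j_*\Ql)_o=R\Gamma(U,\Ql)$.
\end{enumerate}

\subsection{Power sums and local densities}\label{ss:power}
A function $f:\mathbb Z_{>0}\to\mathbb C$ has \emph{complexity at most $h$} if it is a sum of at most $h$ terms $\pm\alpha^r$. By considering the poles of $\sum f(r)T^r$ we see that
\begin{equation}\label{eq:power}
f(r)=O(\rho^r)\text{ as }r\to\infty\quad\Longrightarrow\quad|f(1)|\leq h\rho,
\end{equation}
whatever the implied constant. By a theorem of Bombieri (\cite{Bom}), the number of $\bF_{q^r}$-solutions of $j$ equations of degree at most $k$ in $i$ variables has complexity at most $(4k+9)^{i+j}$.

For $x\in V_e$, the pairs $u,u'\in V_{e-1}$ with $x\cdot u=1$ and $x\cdot u'=t^{2e-1}$ form an affine space of dimension $2(N-2)e$ if $x$ is primitive, and there are none otherwise. So a system of $O(e)$ equations of bounded degree in $O(e)$ variables has complexity $\exp(O(e))$, even if we add the condition that $x$ be primitive.

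For $p\in\bP^1$ we trivialize $\mathcal O(1)$ near $p$ and put
\[
Y_p=\{(x,y)\in\bA^{N+1}\mid x\neq0,\ F(x)=a(p)y^m\}.
\]
This is smooth of dimension $N$. For a place $p$ of $\bF_q(t)$, let $\mathfrak o_p$ be the completed local ring and $\bF_p$ its residue field, of size $q_p$. For $u\in\mathfrak o_p$ we set
\[
\sigma_p(u)=q_p^{-N}\#\{(x,y)\in\bF_p^{N+1}\mid x\neq0,\ F(x)=\bar uy^m\}.
\]
This is unchanged when $u$ is multiplied by the $m$-th or $d$-th power of a unit. Hence $\sigma_p(a)$ and $\sigma(a)=\prod_p\sigma_p(a)$ make sense for a form $a$ whose degree is divisible by $\gcd(m,d)$.

\begin{lemm}\label{lemm:sigma}
If $q$ is large, then $|\sigma_p(u)-1|\leq q_p^{-4}$ for all $p$ and $u$.
\end{lemm}

\begin{proof}
Up to a factor $\bA^1$, the variety being counted is the complement of the vertex in a weighted homogeneous hypersurface of dimension at least $N-1$. By (P1)--(P3) its reduced cohomology vanishes in degrees below $N-2$. Poincar\'e duality, Deligne's bound and \eqref{eq:power} give $\sigma_p(u)-1=O(q_p^{-(N-2)/2})$.
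\end{proof}

\section{The dimension of the space of Campana curves}\label{sec:dim}

Let $\cC_e\subset V_e$ be the set of $x$ such that either $F(x)=0$, or all roots of $F(x)$ other than $0,\infty$ have multiplicity at least $m$. Regarding forms as polynomials, we have $\cC_e\subset\cC_{e+1}$.

\subsection{Cutting a curve into blocks}
Let $\Omega$ be an algebraic closure of $\bk((u))$.

\begin{lemm}\label{lemm:blocks}
Let $\mathfrak B\subset\cC_{kL}$ be constructible. There is a closed set $\mathfrak B'\subset(\cC_L)^k$ of the same dimension such that every $(x_0,\dots,x_{k-1})\in\mathfrak B'$ is related to some $x\in\mathfrak B(\Omega)$ as follows.
\begin{enumerate}
\item If some $F(x_j)\neq0$, then $F(x)\neq0$, and $F(x)$ has at least $\sum(\nu(F(x_j))-2)$ distinct roots in $\Omega^\times$. The sum is over the $j$ with $F(x_j)\neq0$.
\item $\sum_j(L-b(x_j))\leq kL-b(x)$.
\item Suppose that $F(x)=ay^m$ with $a\in\bk[t]$, and that $y^{m-1}\mid\xi\wedge\nabla F(x)$ for a nonzero $\xi\in\Omega[t]^N$. Then there are nonzero $\xi_j\in\bk[t]^N$ with $\sum\deg\xi_j\leq\deg\xi$ such that each nonzero $F(x_j)$ has the form $t^{i}y_j^m$, with $y_j(0)\neq0$ and $y_j^{m-1}\mid\xi_j\wedge\nabla F(x_j)$.
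\end{enumerate}
If a nonzero polynomial $\Phi$ satisfies $\Phi(t,x(t))=0$ on $\mathfrak B$, we can also arrange that $\Phi_j(x_j)=0$ on $\mathfrak B'$ for some nonzero forms $\Phi_j$ in $N$ variables.
\end{lemm}

\begin{proof}
Let $w$ be the convex function on $[0,kL]$ with slope $j-k$ on $[jL,(j+1)L]$ and with $w(0)$ a very negative integer. For $u\in\mathbb G_m$, transform $\mathfrak B$ by multiplying the coefficient of $t^i$ by $u^{-w(i)}$. Let $\mathfrak B'$ be the fiber over $u=0$ of the closure of this family. Every component of the family contains the origin in its limit, so $\dim\mathfrak B'=\dim\mathfrak B$. We embed $\mathfrak B'$ in $V_L^k$ by letting $x_j$ consist of the coefficients with indices in $[jL,(j+1)L]$. By the valuative criterion, each point of $\mathfrak B'$ comes from some $x\in\mathfrak B(\Omega)$ with
\[
x(u^{k-j}t)=u^{c_j}\big(t^{jL}x_j(t)+o(1)\big),
\]
where $c_j-w(0)$ does not depend on $w(0)$.

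For a nonzero polynomial or vector of polynomials $f$ over $\Omega$, let $\init_jf$ be the leading coefficient in $u$ of $f(u^{k-j}t)$, divided by the largest possible power of $t$. The operation $\init_j$ is multiplicative. By the theory of Newton polygons, $\sum_j\deg\init_jf\leq\deg f$, and the roots of a scalar $\init_jf$ are the leading coefficients of the roots of $f$ of valuation $k-j$, counted with multiplicity. Up to powers of $t$, a nonzero $x_j$ equals $\init_jx$, and the same holds for $F(x_j)$ and $\nabla F(x_j)$. This gives $x_j\in\cC_L$ and (1). Applying $\init_j$ to $x=Bz$ gives (2). Since $\init_ja$ is constant, it also gives (3).

Finally, if $w(0)$ is negative enough, the leading coefficient in $u$ of $\Phi(u^{k-j}t,u^{c_j}X)$ is a power of $t$ times a form $\Phi_j(X)$.
\end{proof}

\subsection{Curves of one fixed degree}
In this subsection and the next, $\bk$ has characteristic $0$.

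Let $z\in V_l$ be primitive and birational onto its image $\Gamma\subset\bP^n$. Let $r(z)$ be the dimension of the span of its coordinates, and $p_a(z)$ the arithmetic genus of $\Gamma$. Let $g(z)$ be the codimension in $S_{dl}$ of the space of all $G(z)$ with $G$ a form of degree $d$. Write $\ker(z:\mathcal O^N\to\mathcal O(l))=\bigoplus\mathcal O(-s_i)$ and put $s(z)=\max s_i$.

\begin{lemm}\label{lemm:curves}
\leavevmode
\begin{enumerate}
\item If $r(z)\geq3$, then $g(z)\leq l^2/(2r(z)-4)$.
\item The ideal sheaf of $\Gamma$ is $2s(z)$-regular. The locus $s(z)=s$ has codimension at least $(N-1)(s-1)-l$ in $V_l$.
\item For $i\leq l/2$, the locus $p_a(z)\geq i$ has codimension at least $i(N-i-2)$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) By Castelnuovo's lemma (\cite[III.2]{ACGH}), the Hilbert function of $\Gamma$ increases by at least $\min(l,k(r-2)+1)$ from degree $k-1$ to degree $k$. Now sum over $k$.

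(2) Let $\mathcal M$ be the kernel bundle. By \cite[Proposition 1.2]{GLP}, the ideal of $\Gamma$ is $h^0(A)$-regular for any line bundle $A$ with $H^1(\wedge^2\mathcal M\otimes A)=0$. We take $A=\mathcal O(2s-1)$. Since $H^1(\mathcal M^\vee)=0$, the family of kernel bundles is versal. So the splitting type of $\mathcal M$ occurs in codimension $h^1(\mathcal End\,\mathcal M)\geq\sum_i(s-s_i-1)$.

(3) Choose a partial normalization of $\Gamma$ of arithmetic genus $i$. Its conductor is contained in a divisor $E$ of degree $2i$. All coordinates of $z$ lie in the preimage in $S_l$ of a subspace of codimension $i$ of $H^0(\mathcal O_E(l))$. The divisor and the subspace depend on $2i+i^2$ parameters.
\end{proof}

\begin{prop}\label{prop:fixed}
There is an $L$ such that, for general $F$ and every nonzero form $\Phi$, the set $\{x\in\cC_L\mid\Phi(x)=0\}$ has dimension at most $\iota L-1$.
\end{prop}

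\begin{proof}
We take $L=mN^2$ if $d<C$, and $L=\lceil10N^2/\iota\rceil$ otherwise. Write $x=Bz$ with $z\in V_l$ primitive. We fix $l$ and the multiplicity pattern of $F(z)$. Let $\nu=\nu(F(z))$, with $\nu=0$ if $F(z)=0$. The forms with this pattern make up a smooth variety $\Sigma\subset S_{dl}$ of dimension at most $\nu+1$. A root of $F(z)$ of multiplicity less than $m$ is $0$, $\infty$ or a root of $B$. Hence
\[
h:=(N-d)l+\nu\leq\iota l+(L-l)+2.
\]
Call a family of $z$ \emph{negligible} if its dimension plus $L-l$ is at most $\iota L-1$. This holds if its dimension is at most $h-3$ or at most $\frac34\iota L$.

Put $j=N+3$. If $F(z)\neq0$, let $H$ be the quotient of $F(z)$ by its radical, so that the tangent space to $\Sigma$ is $HS_\nu$. Call $z$ \emph{good} if $l,\nu\geq j$ and
\[
\nabla F(z)\cdot V_{l-j}+HS_{\nu-j}=S_{dl-j}.
\]
This says that $H^1(\mathcal T(-j))=0$, where $\mathcal T$ is the kernel of $(\nabla F(z),H)$. So near a good point, $F^{-1}(\Sigma)$ is smooth of dimension $h+N$, and evaluation at $j$ general points of $\bP^1$ is a smooth map to $(\bA^N)^j$. The good $z$ with $\Phi(z)=0$ therefore have dimension at most $h+N-j=h-3$. It remains to show that the $z$ which are not good are negligible.

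We use the following observation. Suppose that $l\geq j$ and that a nonzero $\alpha\in S_{dl-j}^\vee$ kills $\nabla F(z)\cdot V_{l-j}$. Let $E$ be a nonzero form of least degree all of whose multiples are killed by $\alpha$. Then
\begin{equation}\label{eq:E}
\deg E\geq l-j+2.
\end{equation}
Otherwise $\alpha$ induces a perfect pairing on $\mathcal O_E$, onto which $S_{l-j}$ surjects. Then $E$ divides $\nabla F(z)$, which vanishes nowhere.

\smallskip\noindent\emph{The case $d<C$.} Here $N\geq100d^2$. The $z$ with $l<j$ are negligible. Given $\alpha$ as above, extend it to $S_{dl}$. By \eqref{eq:E}, the induced pairing $S_l\times S_{(d-1)l}\to\bk$ has rank $\rho>l-j$. By \cite[Proposition 10]{HL1}, the cone $\{z\in V_l\mid\alpha(\nabla F(z)\cdot V_l)=0\}$ has codimension at least $N(\lfloor\rho/(d-1)\rfloor-1)$. (This is proved there in all characteristics greater than $d$, and so it holds in characteristic $0$.) Replacing $V_l$ by $V_{l-j}$ removes $Nj$ equations, and $\alpha$ depends on at most $dl$ parameters. So the $z$ admitting some $\alpha$ have dimension at most $(N-99d)l+2N^2$, and they are negligible. At the other $z$ the map $F:V_l\to S_{dl}$ is smooth. Those which are not good have $\nu<j$. They have dimension at most $(N-d)l+j+N$, and they are negligible too.

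\smallskip\noindent\emph{The case $d\geq C$.} We have $L\geq10N$ and $\iota L\geq10N^2$. By treating $d\leq N/2$ and $d>N/2$ separately, we deduce from \eqref{eq:hyp} that $N^2/\iota^2\leq4d/C$. Since $C$ is large,
\[
10L\leq L^2/N\leq Nd/100,\qquad L/\iota\leq N/32.
\]
Let $\mathcal V\subset V_l$ be a locus of codimension $c$, independent of $F$, on which $g(z)\leq g$. For each $z\in\mathcal V$, the condition $F(z)\in\Sigma$ has codimension at least $dl-g-\nu$ in the space of all $F$. So for general $F$,
\begin{equation}\label{eq:incidence}
\dim(\mathcal V\cap F^{-1}(\Sigma))\leq h+N+g-c.
\end{equation}

\emph{Step 1: a bound for all birational $z$.} Those with $r=r(z)\leq\iota/4$ have dimension at most $r(N+l+1)\leq\iota L/2$. If $\iota/4<r\leq N/2$, then $g\leq4l^2/\iota\leq Nl/8$ and $c=(N-r)(l+1-r)$, so that $g-c\leq N^2/4-3Nl/8$. If $r>N/2$, then $g\leq Nd/50\leq N^2/25$. Hence, for every multiplicity pattern, the birational $z$ have dimension at most $\max(h+N^2/2,\iota L/2)$. It follows that those with $l<L/2$ are negligible, and so are those with $l\geq L/2$ and $r\leq N/2$.

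\emph{Step 2: covers.} Constant $z$ are negligible. Suppose that $z=z_0\circ\varphi$ with $z_0$ birational and $\varphi$ of degree $k\geq2$. The Riemann--Hurwitz formula gives $\nu_0\leq\nu/k+2$, so that $h_0\leq h/k+2\leq\iota L/2+3$. As $\varphi$ depends on at most $2L+2$ parameters, these $z$ are negligible by Step 1.

\emph{Step 3: singular curves.} We may now assume that $z$ is birational, $l\geq L/2$ and $g(z)\leq Nd/50$. The locus $s(z)\geq d/4$ has codimension at least $Nd/5$, so it is negligible by \eqref{eq:incidence}. Outside it, $\Gamma$ is $k$-regular for $k=\lfloor d/2\rfloor$, and so $g(z)=p_a(z)$. If $p_a(z)\geq2$, then Lemma~\ref{lemm:curves}(3) with $i=\min(p_a(z),\lfloor N/4\rfloor)$ gives $g-c\leq-N-3$. So we may assume that $p_a(z)\leq1$, that is, $\Gamma$ is smooth or has a single node or cusp. Since $d\geq m$, we have $N-d\leq\iota-1$. So \eqref{eq:incidence} shows that the $z$ with $\nu<j$ are negligible.

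\emph{Step 4: obstructed curves.} If one of the remaining $z$ is not good, there is an $\alpha$ as above which also kills $HS_{\nu-j}$. The triples $(z,F(z),[\alpha])$ lie in a family, independent of $F$, of dimension at most $N(l+1)+dl$. Fix such a triple. Prescribing $F(z)$ imposes at least $dl$ conditions on $F$. The number of further conditions imposed by $\alpha$ is at least the codimension in $V_{l-j}$ of
\[
W=\{v\mid\alpha(\nabla G(z)\cdot v)=0\text{ for all }G\in I_\Gamma(d)\}.
\]
Let $E_0$ be the conductor of $\Gamma$, which has degree at most $2$. By regularity, every multiple of $E_0$ in $S_{(d-k)l}$ is the restriction of a form of degree $d-k$. So for $v\in W$ and $G\in I_\Gamma(k)$, the functional $\alpha$ kills all multiples of $E_0\,\nabla G(z)\cdot v$. This form has degree at most $(dl-j)/2$. By Sylvester's theorem on apolar binary forms, it is divisible by $E$.

Since $I_\Gamma(k)$ generates the ideal sheaf, the vectors $\nabla G(z)$ generate a subsheaf of finite colength in a subbundle of rank $N-2$. The colength is $0$, $2$ or $3$ in the smooth, nodal and cuspidal cases. By \eqref{eq:E}, there is thus a divisor of degree $l-j-3$ modulo which all $v\in W$ lie in a fixed subbundle of rank $2$. Hence $\dim W\leq2l+4N$. For general $F$ these $z$ have dimension at most $Nj+2l+4N\leq\frac34\iota L$.
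\end{proof}

Put $\kappa=1/L$. Combining Proposition~\ref{prop:fixed} with the last statement of Lemma~\ref{lemm:blocks}, we obtain a constant $C_0$ such that, for general $F$, all $e$ and every nonzero polynomial $\Phi$,
\begin{equation}\label{eq:nondominant}
\dim\{x\in\cC_e\mid\Phi(t,x(t))=0\}\leq(\iota-\kappa)e+C_0.
\end{equation}
From now on we fix $\mu=\kappa/(8N)$.

\subsection{Curves of large degree in characteristic $0$}

\begin{defi}
A point $x\in\cC_e$ is \emph{$\gamma$-exceptional} if one of the following holds:
\begin{enumerate}
\item[(E1)] $F(x)=0$;
\item[(E2)] $b(x)\geq\gamma e$;
\item[(E3)] $\nu(F(x))\leq(d/m-\gamma)e$;
\item[(E4)] $F(x)=t^iy^m$ with $y(0)\neq0$, and $y^{m-1}\mid\xi\wedge\nabla F(x)$ for some nonzero $\xi\in\bk[t]^N$ of degree at most $(\theta d-1+2\mu)e$.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:charzero}
Let $F$ be general and $0<\gamma\leq\mu/(m+d)$. If $e$ is large in terms of $\gamma$, then $\dim\cC_e\leq\iota e+N+2$, and the $\gamma$-exceptional locus has dimension at most $(\iota-\frac\gamma{4d})e$.
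\end{prop}

\begin{proof}
Call an irreducible $\mathfrak B\subset\cC_e$ \emph{big} if its dimension exceeds the bound in \eqref{eq:nondominant}. For big $\mathfrak B$, the map $(x,t)\mapsto(x(t),t)$ is dominant. So a general $x\in\mathfrak B$ has $F(x)\neq0$, and by generic smoothness the tangent space $T_x\mathfrak B\subset V_e$ spans $\bk(t)^N$.

Let $p$ be a root of $F(x)$ of multiplicity $f_p$, and let $b_p=\ord_px$. As $x$ moves in $\mathfrak B$, the point $p$ moves and these orders stay constant. So after adding a scalar multiple of the local derivative $x'$, each $v\in T_x\mathfrak B$ satisfies
\[
\ord_pv\geq b_p,\qquad\ord_p(\nabla F(x)\cdot v)\geq f_p.
\]
These conditions have colength $Nb_p+f_p-db_p$. Hence $T_x\mathfrak B$ consists of sections of a subsheaf of $\mathcal O(e)^N$ of rank $N$ and degree at most $(N-d)(e-b)+\nu$, where $b=b(x)$ and $\nu=\nu(F(x))$. This subsheaf is generically generated by its sections, so it has no $H^1$. Since $\nu\leq d(e-b)/m+b+2$, we get
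\[
\dim\mathfrak B\leq(N-d)(e-b)+\nu+N\leq\iota e-(\iota-1)b+N+2.
\]
This bounds $\dim\cC_e$ and disposes of the locus $b\geq\gamma e/(2d)$, which contains (E2). For smaller $b$, the first inequality disposes of (E3).

Now let $\mathfrak B$ be a family satisfying (E4) but not (E1)--(E3), on which $x$ is constant modulo $t^j$, where $j=\lceil3\mu e\rceil+2m$. We claim that $\mathfrak B$ is not big. A tangent vector $v$ at a general point satisfies $y^{m-1}\mid\nabla F(x)\cdot v$. Contracting $\xi\wedge\nabla F(x)$ with $v$ gives $y^{m-1}\mid(\xi\cdot v)B^{d-1}$, where $x=Bz$. Also $t^j\mid v$. So $\xi\cdot v$ is divisible by a polynomial of degree at least
\[
j+(m-1)\big((d/m-\gamma)e-2\big)-(d-1)\gamma e>(\theta d+2\mu)e\geq\deg(\xi\cdot v).
\]
Hence $\xi\cdot v=0$ for all $v$, which proves the claim. This part of the exceptional locus therefore has dimension at most $(\iota-\kappa)e+C_0+Nj\leq(\iota-\kappa/2)e$.
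\end{proof}

\subsection{Passing to large characteristic}

\begin{prop}\label{prop:charp}
There are a nonzero integer polynomial $P$ and constants $0<\epsilon\leq\gamma\leq\mu/(100(m+d)^2)$ such that the following hold over any $\bk$, when $P(F)\neq0$ and $e$ is large.
\begin{enumerate}
\item Fix a nonzero $a\in\bk[t]$. Consider the $x\in\cC_e$ with $F(x)=ay^m$, where either $y=0$ or $y^{m-1}\mid\xi\wedge\nabla F(x)$ for some $\xi\neq0$ of degree at most $(\theta d-1+\mu)e$. They form a set of dimension at most $(\iota-2m\gamma)e$.
\item The $x\in\cC_e$ satisfying \textup{(E1)}, \textup{(E2)} or \textup{(E3)} form a set of dimension at most $(\iota-\epsilon)e$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $0<\gamma'\leq\mu/(m+d)$ and $\rho=\gamma'/(4d)$. Choose a new $L$, so large that Proposition~\ref{prop:charzero} holds for $\gamma'$ in degree $L$ and $\rho\gamma'L\geq4d(N+3)$. The conclusion of that proposition in this one degree is a constructible condition on the scheme of forms over $\mathbb Z$. It holds at the generic point, and so on a nonempty open subscheme. For $F$ in this subscheme, the tuples in $(\cC_L)^k$ with at least $\rho k$ entries that are $\gamma'$-exceptional have dimension at most $k(\iota L-1)$.

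Apply Lemma~\ref{lemm:blocks} with $k=\lceil e/L\rceil$ to a subset of $\cC_e$. If fewer than $\rho k$ of the blocks of $x$ are $\gamma'$-exceptional, then $F(x)\neq0$ and
\begin{gather*}
e-b(x)\geq(1-\rho)(1-\gamma')e>(1-2\gamma')e,\\
\nu(F(x))\geq(1-\rho)(d/m-\gamma'-2/L)e>(d/m-2\gamma')e.
\end{gather*}
Moreover any $\xi$ as in Lemma~\ref{lemm:blocks}(3) has degree at least
\[
(1-\rho)(\theta d-1+2\mu)e>(\theta d-1+\mu)e.
\]
So the set in (1), and the set in (2) for $\gamma=2\gamma'$, have dimension at most $(\iota-\frac1{2L})e$ for large $e$.

We use this first with $\gamma'=\mu/(m+d)$. This gives (1) for every sufficiently small $\gamma$. We fix such a $\gamma$ and use the argument again with $\gamma'=\gamma/2$ to get (2). We choose $P$ to vanish outside the two open subschemes, and to be divisible by $md$ and by the discriminant.
\end{proof}

We fix $P,\gamma,\epsilon$, and we assume for the rest of the paper that $P(F)\neq0$ and that $e$ is large.

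\begin{defi}
A point $X=(x,y)\in Z(e,a)$ is \emph{flexible} if $b(x)\leq\gamma e$ and $\mu_{\min}(X)\geq\mu e/2$.
\end{defi}

\begin{coro}\label{coro:dim}
Let $a$ be $m$-full away from $0,\infty$, with $\deg a\leq m(m+1)\gamma e$.
\begin{enumerate}
\item The points of $Z(e,a)$ which are not flexible have dimension at most $(\iota-\epsilon)e$.
\item The locus $b(x)\geq j$ in $Z(e,a)$ has dimension at most $\max(\iota e-(\iota-1)j+N,(\iota-\epsilon)e)$.
\item $\dim M(e,a)\leq\max(\sv(e,a),(\iota-2m\gamma)e)$.
\end{enumerate}
\end{coro}

\begin{proof}
The projection $Z(e,a)\to\cC_e$ has finite fibers. Suppose that $x$ lies outside the set in Proposition~\ref{prop:charp}(1), and put $H=ay^{m-1}$. Then $K_X$ is the sheaf of $v\in\mathcal O(e)^N$ with $H\mid\nabla F(x)\cdot v$. A nonzero map $K_X\to\mathcal O(\lambda)$ has the form $v\mapsto\xi\cdot v/H$, with $\xi$ of degree at most $\lambda+(\theta d-1)e+(\deg a)/m$. Evaluating it on the Koszul syzygies of $\nabla F(x)$ gives $H\mid\xi\wedge\nabla F(x)$. Hence $\mu_{\min}(X)\geq\mu e-(\deg a)/m\geq\mu e/2$. This proves (3), and together with Proposition~\ref{prop:charp}(2) it proves (1).

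By \eqref{eq:divide}, the flexible points with a given base divisor $B$ of degree $b$ have dimension at most $\sv(e-b,a_B)\leq\iota(e-b)+N$. Letting $B$ vary gives (2).
\end{proof}

\section{The cohomology of the space of Campana curves}\label{sec:coh}

We put
\[
\sR=\Big\lfloor\frac{\epsilon e}{20N}\Big\rfloor,\qquad\delta=\frac\epsilon{200N}.
\]
Let $a$ be $m$-full of degree at most $\delta e$, and write $Z=Z(e,a)$. For a finite set $T\subset\bP^1(\bk)$, let $Z_T\subset Z$ be the open set where $x(p)\neq0$ for all $p\in T$. The goal of this section is the following theorem.

\begin{theo}\label{theo:indep}
For every $T$, the map $R\Gamma(\prod_{p\in T}Y_p,\Ql)\to R\Gamma(Z_T,\Ql)$ induced by evaluation has cone in $D^{\geq\sR}$.
\end{theo}

We argue by induction on $\#T$. The case $T=\emptyset$ is (P5). Otherwise we choose coordinates so that $T=T'\sqcup\{0\}$ and $a=t^{k_0}a'(t)$ with $a'(0)=1$. In order to rotate around $0$ we pass to the family
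\[
\cZ=\{(x,y,s)\in V_e\times S_{e_0}\times\bA^1\mid F(x)=t^{k_0}a'(s^mt)y^m\}.
\]
Corollary~\ref{coro:dim} applies to each fiber over $\bA^1$. Let $U'\subset\cZ$ be the open set where $s\neq0$ and $x(p/s^m)\neq0$ for all $p\in T'$.

\subsection{Local models}
For $J\leq\gamma e$, let $\cZ_J\subset\cZ$ be the locus $t^J\mid x$, and let $U_J\subset\cZ_J$ be the open set where $\ord_0x=J$. As in Section~\ref{ss:spaces}, we write $x=t^Jz$ and $y=t^{J^*}w$, where $J^*=\max(0,\lceil(dJ-k_0)/m\rceil)$. Then $\cZ_J$ is given by
\[
F(z)=t^{k_J}a'(s^mt)w^m,\qquad k_J=k_0+mJ^*-dJ.
\]
Let $\sv_J$ be the number of variables minus the number of equations here. Then
\[
\sv_0=\sv(e,a)+1,\qquad\sv_0-\sv_J=(N-d)J+J^*\geq-\delta e.
\]
For $c\geq1$ we define the jet scheme
\[
\cJ_{J,c}=\{(z,w)\in(\bk[t]/t^c)^{N+1}\mid F(z)=t^{k_J}w^m\}.
\]
Its open subset $\cJ_{J,c}^\circ=\{z(0)\neq0\}$ is smooth of dimension $Nc$. We have a map
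\[
\pi=\pi_{J,c}:\cZ_J\to\cJ_{J,c},\qquad(z,w,s)\mapsto(z,a'(s^mt)^{1/m}w).
\]
For $c\leq\gamma e$, (P2) shows that $\pi^*$ raises depth by at least $\sv_J-Nc$. We write $U_{J,i}\subset U_J$ and $\cJ^\circ_{J,c,i}\subset\cJ^\circ_{J,c}$ for the open sets where $\partial_iF(z(0))\neq0$. They form covers as $i$ varies.

The map $\pi$ is not smooth at curves with base points, because base points move. The next lemma, an adaptation of Drinfeld's construction \cite{Dri}, corrects this.

\begin{lemm}\label{lemm:model}
Let $J\leq J_1\leq\gamma e$ and $1\leq c\leq\gamma e$, fix $i$, and put $r=(d-1)(J_1-J)$. There are an \'etale map $\cZ'\to\cZ_J$, which is an isomorphism over $U_{J_1,i}$, and a factorization $\cZ'\xrightarrow{\phi}\cD\xrightarrow{\psi}\cJ_{J,c}$ of $\pi$ with the following properties.
\begin{enumerate}
\item $\psi^*$ raises depth by at least $(2N-1)r$.
\item $U_{J_1,i}=\phi^{-1}(S)$ for a smooth locally closed $S\subset\cD$ of dimension $Nc+(2N-1)r-(\sv_J-\sv_{J_1})$. The map $U_{J_1,i}\to S$ factors through $\cJ^\circ_{J_1,c+2r,i}$.
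\item \'Etale locally around any flexible point of $U_{J_1,i}$, there is a map $\phi':\cZ'\to\cD'$ such that $(\phi,\phi')$ is smooth. If $J=0$, then $U'$ is locally the preimage of an open subset of $\cD'$.
\end{enumerate}
\end{lemm}

\begin{proof}
For a monic polynomial $Q$ of degree $r$, let $I_Q\subset\bk[t]^{N+1}$ consist of the vectors whose $i$-th entry is divisible by $t^cQ$ and whose other entries are divisible by $t^cQ^2$. We define
\[
\cD=\big\{(Q,(z,w)\bmod I_Q)\ \big|\ Q\mid\partial_iF(z),\ \ t^cQ^2\mid F(z)-t^{k_J}w^m\big\}.
\]
By Taylor's formula and the first condition, the second condition does not depend on the representative. Reduction modulo $t^c$ defines $\psi$. The scheme $\cD$ is cut out in $\cJ_{J,c}\times\bA^{(2N+2)r}$ by $3r$ equations, which gives (1).

A point of $\cZ'$ consists of a point $(z,w,s)\in\cZ_J$, a monic factor $Q$ of $\partial_iF(z)$ of degree $r$ whose cofactor is prime to $tQ$, and a unit $\rho\in\bk[t]/t^cQ^2$ with $\rho^m=a'(s^mt)$ and $\rho(0)=1$. By Hensel's lemma $\cZ'$ is \'etale over $\cZ_J$. Over $U_{J_1,i}$ we must have $Q=t^r$, and then $\rho$ is unique. We put $\phi=(Q,(z,\rho w))$.

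(2) Write $j=J_1-J$ and $j^*=J_1^*-J^*$. Let $S$ be the reduced locus where $Q=t^r$ and $z=t^jz_1$ with $\partial_iF(z_1(0))\neq0$. Since $c+2r>dj$, the equation of $\cD$ forces $w=t^{j^*}w_1$ on $S$, and it becomes
\[
F(z_1)\equiv t^{k_{J_1}}w_1^m\pmod{t^{c+r-j}}.
\]
The $i$-th entry of $z_1$ is given modulo $t^{c+r-j}$, its other entries modulo $t^{c+2r-j}$, and $w_1$ modulo $t^{c+2r-j^*}$. So $S$ is \'etale over the affine space of the last two groups of coordinates, which has the stated dimension. The factorization is clear from this description.

(3) Fix a flexible point $X=(z,w,s)$. Choose $v\in\bk^N$ such that $\partial_vF(z)$ has order exactly $(d-1)\ord_pz$ at every base point $p\neq0$. Choose an affine coordinate on $\bP^1$ in which these base points are finite. \'Etale locally around $X$, the corresponding zeros of $\partial_vF(z)$ define a monic factor $Q'$ which is prime to its cofactor and to $tQ$. We define $\cD'$ in the same way as $\cD$, with $Q'$ in place of $Q$, with $c=0$, with $v$ in place of the $i$-th basis vector, and with the equation of $\cZ_J$. Thus $s$ is one of its coordinates. Reduction defines $\phi'$.

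Let $E$ be the divisor of $t^cQ^2Q'^2$. By \eqref{eq:divide},
\[
\deg E\leq2d\gamma e\leq\mu e/4\leq\mu_{\min}(z,w).
\]
Let $\mathcal I\subset\mathcal O(e-J)^N\oplus\mathcal O(e_0-J^*)$ be the subsheaf defined by $I_Q$ and its analogue for $Q'$. The derivative of the equation of $\cZ_J$ at $X$ maps $\mathcal I$ onto $\mathcal O(d(e-J))(-E)$. Indeed, this holds along $E$ by the choice of $Q$ and $Q'$, and elsewhere because $\nabla F(z)\neq0$. The kernel contains $K_{(z,w)}(-E)$ with torsion quotient, so it has no $H^1$. Hence $H^1(\mathcal I)=0$, and the derivative is surjective on global sections.

Now pass to the \'etale cover of a neighborhood in $\cD\times\cD'$ obtained by adjoining $\rho$. The pairs $(z,w)$ with the prescribed residues form an affine bundle over it, with fiber $H^0(\mathcal I)$. On this bundle the equation of $\cZ_J$ is divisible by $t^cQ^2Q'^2$, and $\cZ'$ is locally the zero scheme of the quotient. We have just shown that the fiberwise derivative of the quotient is surjective. So $(\phi,\phi')$ is smooth.

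Finally let $J=0$ and $p\in T'$. Near $X$, the condition $x(p/s^m)=0$ implies that $p/s^m$ is a root of $Q'$. It therefore depends only on $s$, $Q'$ and $x\bmod Q'$, and it is closed in these.
\end{proof}

\subsection{Independence}
Let $\beta:\mathcal Y\to\cZ$ be the inclusion of the closure of the non-flexible locus, so that $\dim\mathcal Y\leq(\iota-\epsilon)e+1$. Call a complex on $\cZ$ \emph{deep} if it has depth at least $\sv_0-\epsilon e/2$. By (P1) and (P3),
\begin{equation}\label{eq:deep}
\beta^!\mathcal F\in D^{\geq\sR+2}\quad\text{for every deep }\mathcal F.
\end{equation}
Let $\mathcal B$ be the direct image of $\Ql$ from $U'$ to $\cZ$. It lies in $D^{\geq0}$ and has depth at least $\sv_0$. Call $\mathcal F$ \emph{harmless} if $\beta^!(\mathcal F\otimes\mathcal B)\in D^{\geq\sR+1}$. We have three formal properties:
\begin{enumerate}
\item[(H1)] An extension of harmless complexes is harmless.
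\item[(H2)] Every complex in $D^{\geq\sR+1}$ is harmless.
\item[(H3)] If two deep complexes are isomorphic on $\cZ\setminus\mathcal Y$ and one is harmless, then so is the other.
\end{enumerate}
For (H3), compare both complexes with the direct image of their common restriction, and use \eqref{eq:deep}, (H1) and (H2).

\begin{prop}\label{prop:harmless}
Let $0\leq J\leq\sR$ and $1\leq c\leq2dJ+1$. Let $\mathcal H$ be a complex on $\cJ^\circ_{J,c}$ of depth at least $Nc+\sv_0-\sv_J-J$. Then the direct image $\mathcal F$ of $\pi^*\mathcal H$ from $U_J$ to $\cZ$ is harmless.
\end{prop}

\begin{proof}
We use descending induction on $J$. Note that $c\leq\gamma e$. Let $\mathcal G$ be the direct image of $\mathcal H$ on $\cJ_{J,c}$, and let $\mathcal F_1$ be $\pi^*\mathcal G$, extended by zero from $\cZ_J$ to $\cZ$. Both $\mathcal F$ and $\mathcal F_1$ have depth at least $\sv_0-J$.

The complex $\mathcal F_1\otimes\mathcal B$ is the restriction of $\mathcal G\boxtimes\mathcal B$ to the graph of $\pi$. This graph is cut out in $\cJ_{J,c}\times\cZ$ by $NJ+(N+1)c$ equations. So $\mathcal F_1\otimes\mathcal B$ has depth at least
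\[
\sv_0-\delta e-(N+1)J-c\geq\sv_0-\epsilon e/2.
\]
By \eqref{eq:deep}, $\mathcal F_1$ is harmless.

It remains to treat the cone $\mathcal Q$ of the base change map $\mathcal F_1\to\mathcal F$. It is supported on $\cZ_{J+1}$ and has depth at least $\sv_0-J-1$. We stratify $\cZ_{J+1}$ by $\cZ_{\sR+1}$ and the sets
\[
U_{J_1,i}\setminus\bigcup_{i'<i}U_{J_1,i'}\qquad(J<J_1\leq\sR).
\]
Then $\mathcal Q$ is an iterated extension of the deep complexes $j_*j^!\mathcal Q$, where $j$ runs over the inclusions of the strata.

For the stratum $\cZ_{\sR+1}$, Corollary~\ref{coro:dim}(2) and (P3) show that $j_*j^!\mathcal Q$ lies in degrees at least
\[
\min\big((\iota-1)\sR,\epsilon e\big)-\delta e-\sR-1\geq\sR+1.
\]
So it is harmless by (H2).

For any other stratum we apply Lemma~\ref{lemm:model}. Let $\mathcal Q_{\cD}$ be the cone of the map from $\psi^*\mathcal G$ to the direct image of $\psi^*\mathcal H$ on $\cD$. By (P4), we have $\mathcal Q\cong\phi^*\mathcal Q_{\cD}$ on a neighborhood of $U_{J_1,i}\setminus\mathcal Y$ in $\cZ'$, and there $\phi^*$ commutes with $!$-restriction to $S$. Put $c_1=c+2r\leq2dJ_1+1$. Let $\mathcal H'$ be the pullback to $\cJ^\circ_{J_1,c_1,i}$ of the $!$-restriction of $\mathcal Q_{\cD}$ to $S$. Its depth is at least
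\[
(Nc+\sv_0-\sv_J-J)+(2N-1)r-1+(Nc_1-\dim S)\geq Nc_1+\sv_0-\sv_{J_1}-J_1.
\]
Our stratum is the preimage of a closed subset of $\cJ^\circ_{J_1,c_1,i}$. Take the $!$-restriction of $\mathcal H'$ to this subset, and let $\mathcal H_1$ be its direct image on $\cJ^\circ_{J_1,c_1}$. It satisfies the same bound on depth. By Lemma~\ref{lemm:model}(3) with $r=0$, (P4) applies to $\pi_{J_1,c_1}$ on $U_{J_1}\setminus\mathcal Y$. So outside $\mathcal Y$, the complex $j_*j^!\mathcal Q$ is the direct image of $\pi_{J_1,c_1}^*\mathcal H_1$. It is harmless by the induction hypothesis and (H3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:indep}]
Let $\mathcal A$ and $\mathcal E$ be the direct images of $\Ql$ from $U_0$ and from $U_0\cap U'$ to $\cZ$. By Lemma~\ref{lemm:model}(3) with $J=0$ and by (P4), the map $\mathcal A\otimes\mathcal B\to\mathcal E$ is an isomorphism outside $\mathcal Y$. The complex $\mathcal E$ is deep, and $\mathcal A$ is harmless by Proposition~\ref{prop:harmless}. So the cone of this map lies in $D^{\geq\sR}$.

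The group $\mathbb G_m$ acts on $\cZ$ in two ways, sending $(x,y,s)$ to
\[
(\lambda^mx,\lambda^dy,s)\qquad\text{and}\qquad(x(\lambda^mt),\lambda^{k_0}y(\lambda^mt),\lambda s).
\]
Both actions preserve $U_0$ and $U'$, and their product contracts $\cZ$ to the origin. Taking stalks there and using (P5), we find that the cup product
\[
R\Gamma(U_0)\otimes R\Gamma(U')\to R\Gamma(U_0\cap U')
\]
has cone in $D^{\geq\sR}$.

The second action contracts $U_0$ onto a copy of $Y_0$ if $k_0=0$. If $k_0>0$, it contracts $U_0$ onto the locus $y=0$ in $Y_0$, and $Y_0$ is the product of this locus with $\bA^1$. In both cases evaluation at $0$ identifies $R\Gamma(Y_0)$ with $R\Gamma(U_0)$. The same action gives isomorphisms $U'\cong Z_{T'}\times\mathbb G_m$ and $U_0\cap U'\cong Z_T\times\mathbb G_m$, which respect evaluation at $0$ apart from this factor $\bA^1$. Removing the factor $R\Gamma(\mathbb G_m)$, we see that $R\Gamma(Y_0)\otimes R\Gamma(Z_{T'})\to R\Gamma(Z_T)$ has cone in $D^{\geq\sR}$. The induction hypothesis completes the proof.
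\end{proof}

\section{Counting Campana rational curves}

We now let $F$ be defined over $\bF_q$, with $q$ large and $P(F)\neq0$, and we take $\bk=\overline{\bF}_q$.

\subsection{The sieve for base points}
Let $a$ be an $m$-full form over $\bF_q$ with $\deg a\leq\delta e$ and $\deg a\equiv de\bmod m$. We write $Z,M,\sv$ for $Z(e,a),M(e,a),\sv(e,a)$, and we put $K=\lfloor\sR/4\rfloor$. Let $\sigma^{(r)}(a)$ be the Euler product $\sigma(a)$ computed over $\bF_{q^r}$.

\begin{prop}\label{prop:sieve}
With an implied constant which may depend on everything except $r$, we have
\[
q^{-r\sv}\#M(\bF_{q^r})=\sigma^{(r)}(a)+O(q^{-r(K-3)/2}).
\]
\end{prop}

\begin{proof}
Let $\omega$ be the dualizing complex of $Z$. By (P2) and duality, $\omega\in{}^pD^{\leq-\sv}$. So for any sheaf $\mathcal L$ whose support has dimension at most $h$,
\begin{equation}\label{eq:omega}
R\Gamma_c(Z,\omega\otimes\mathcal L)\in D^{\leq h-\sv}.
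\end{equation}
Let $M'$ be the complement in $M$ of the closure of the non-flexible locus. It is smooth of dimension $\sv$. So $H_c^{-i}(M',\omega)$ has weights at most $-i$, and the trace of $\mathrm{Frob}^r$ on $R\Gamma_c(M',\omega)$ is $q^{-r\sv}\#M'(\bF_{q^r})$. By Corollary~\ref{coro:dim}(1), it suffices to prove the proposition for $M'$.

\emph{Step 1: the filtration.} Let $A$ consist of $\infty$ and the roots of $a$. The scheme $\{(X,p)\in Z_A\times\bP^1\mid x(p)=0\}$ is finite over $Z_A$. Let $\mathcal P$ be the direct image of its constant sheaf. Exterior multiplication by $1\in\mathcal P$ makes $\wedge^\bullet\mathcal P$ a resolution of the extension by zero of $\Ql$ from $M$ to $Z_A$. If we keep only the terms of degree at most $K$, we create one more cohomology sheaf, in degree $K$ and supported where $b(x)>K$. Now apply \eqref{eq:omega} and Corollary~\ref{coro:dim}. In degrees at least $-K+2$, the cohomology of $R\Gamma_c(M',\omega)$ agrees with that of a filtered complex with graded pieces
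\[
\Pi_k=R\Gamma_c(Z_A,\omega\otimes\wedge^k\mathcal P)[-k],\qquad0\leq k\leq K.
\]
Let $\mathrm{Conf}_k$ be the variety of subsets $T\subset\bP^1\setminus A$ with $k$ elements, and let $Z^T\subset Z_A$ be the locus $x|_T=0$. The sheaf $\wedge^k\mathcal P$ is the direct image with compact supports of the sign local system on $\{(X,T)\mid X\in Z^T\}$. Hence $\Pi_k=R\Gamma_c(\mathrm{Conf}_k,\mathcal K_k)[-k]$ for a complex $\mathcal K_k$ with stalks $R\Gamma_c(Z^T,\omega|_{Z^T})\otimes\mathrm{sgn}$.

\emph{Step 2: the stalks.} The complex $R\Gamma_c(Z^T,\omega|_{Z^T})$ is dual to the cohomology of $Z_A$ with supports in $Z^T$. The latter is the total fiber of the cube formed by the $R\Gamma(Z_{A\cup T'})$ with $T'\subset T$. So by Theorem~\ref{theo:indep}, evaluation induces a Galois equivariant map
\[
R\Gamma_c(Z^T,\omega|_{Z^T})\to\bigotimes_{p\in A}R\Gamma(Y_p)^\vee\otimes\bigotimes_{p\in T}\mathrm{Cone}\big(R\Gamma(Y_p)^\vee\to\Ql\big)
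\]
which is an isomorphism in degrees greater than $-\sR$. In degree $-i$, the target has weights at most $-i+k$. Suppose that $T$ is defined over $\bF_{q^r}$. After twisting by $\mathrm{sgn}[-k]$, the trace of Frobenius on the target is
\begin{equation}\label{eq:trace}
\prod_{p\in A}\sigma_p(a)\prod_{p\in T}(\sigma_p(a)-1),
\end{equation}
where $p$ now runs over closed points of $\bP^1_{\bF_{q^r}}$.

Put $\Pi_k'=R\Gamma_c(\mathrm{Conf}_k,\tau_{>-\sR}\mathcal K_k)[-k]$. Since $3k-\sR\leq-K$, it agrees with $\Pi_k$ in degrees at least $-K+2$. By Deligne's theorem (\cite[3.3.1]{Del}), $H^{-i}(\Pi_k')$ has weights at most $-i$ for all $i$. By the trace formula, the trace of $\mathrm{Frob}^r$ on $\Pi'_k$ is the sum of \eqref{eq:trace} over $T\in\mathrm{Conf}_k(\bF_{q^r})$, up to $O(q^{rk-r(\sR-k)/2})=O(q^{-rK/2})$.

\emph{Step 3: the weights.} Put $w=K-4$, and pass everywhere to the part of weight at least $-w$. For $R\Gamma_c(M',\omega)$ and for $\Pi'_k$, this part lies in degrees at least $-w$. So for $\Pi_k$ it vanishes in degree $-w-1$. In the spectral sequence of the filtration, no differential therefore joins a total degree below $-w$ to a total degree at least $-w$. Hence, in weights at least $-w$, the class of $R\Gamma_c(M',\omega)$ in the Grothendieck group is the sum of the classes of the $\Pi'_k$. The lower weights of these complexes contribute $O(q^{-r(w+1)/2})$ to their traces. Finally, by Lemma~\ref{lemm:sigma}, the sum of \eqref{eq:trace} over all $T$ with at most $K$ elements is $\sigma^{(r)}(a)+O(q^{-rK})$.
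\end{proof}

\begin{theo}\label{theo:HL}
There is an $\eta>0$ such that, for $q$ large and uniformly in $a$ as above,
\[
\#M(e,a)(\bF_q)=q^{\sv(e,a)}\big(\sigma(a)+O(q^{-\eta e})\big).
\]
\end{theo}

\begin{proof}
In order to apply \eqref{eq:power}, we approximate $\sigma^{(r)}(a)$ by a function of small complexity. For $k\leq K$, consider the triples $(x,y,E)$ over $\bF_{q^r}$ in which $x\in V_e$ is primitive, $y\in S_{e_0}$, and $E$ is an effective divisor of degree $k$ on which $F(x)-ay^m$ vanishes. Let $n_k(r)$ be their number divided by $q^{r(N(e+1)+e_0+1-k)}$. We represent $E$ by a monic polynomial and introduce its cofactor as a new unknown. By Section~\ref{ss:power}, $n_k$ then has complexity $\exp(O(e))$.

We evaluate $n_k(1)$ with constants independent of $q,e,a$. Put $\lambda_p=1-q_p^{-N}$. By Hensel's lemma, there are $q^{Nk}\prod_{p\mid E}\sigma_p(a)$ solutions $(x,y)$ modulo $E$ with $x$ nowhere zero on $E$. By M\"obius inversion, a proportion $\prod_{p\nmid E}\lambda_p+O(q^{-e})$ of each such residue class is primitive. So up to $O(q^{k-e})$, the number $n_k(1)$ is the coefficient of $u^k$ in
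\[
\prod_p\Big(\lambda_p+\frac{\sigma_p(a)u^{\deg p}}{1-u^{\deg p}}\Big)=\frac{\prod_p\big(\lambda_p+(\sigma_p(a)-\lambda_p)u^{\deg p}\big)}{(1-u)(1-qu)}.
\]
By Lemma~\ref{lemm:sigma}, the numerator converges absolutely and is uniformly bounded for $|u|\leq q$. Its value at $u=1$ is $\sigma(a)$. Applying this over $\bF_{q^r}$ gives
\[
n_K(r)-q^rn_{K-1}(r)=\sigma^{(r)}(a)+O(q^{-rK})
\]
with a uniform constant.

The function $q^{-r\sv}\#M(\bF_{q^r})-n_K(r)+q^rn_{K-1}(r)$ has complexity $\exp(O(e))$, and it is $O(q^{-r(K-3)/2})$ by Proposition~\ref{prop:sieve}. By \eqref{eq:power}, its value at $r=1$ is at most $\exp(O(e))\,q^{-(K-3)/2}$ in absolute value. Since $K\geq\epsilon e/(100N)$, the theorem follows for $q$ large.
\end{proof}

\subsection{The main result}
Call a nonzero form, or its divisor, \emph{basic} if all its multiplicities lie in $[m+1,2m-1]$. Every $m$-full divisor is uniquely the sum of a basic divisor and $m$ times an effective divisor. A basic form can be written as
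\begin{equation}\label{eq:basic}
a=\lambda\prod_{i=1}^{m-1}y_i^{m+i},
\end{equation}
with $\lambda$ a nonzero scalar and the $y_i$ forms which are monic as polynomials. The expressions \eqref{eq:basic} of degree $j$ depend on at most $j/(m+1)+1$ parameters. So $\sum q^{-(\deg a)/m}$, taken over basic $a$, converges geometrically.

\begin{theo}\label{theo:main}
There is an $\eta>0$ such that for $q$ large we have $\mathsf N(e)=(\mathsf c_e+O(q^{-\eta e}))q^{\iota e}$, where
\[
\mathsf c_e=\frac{q^N}{(q-1)^2}\sum_{\substack{a\text{ basic}\\ \deg a\equiv de\bmod m}}q^{-(\deg a)/m}\,\sigma(a).
\]
\end{theo}

\begin{proof}
A Campana curve is represented by $q-1$ primitive vectors $x$. For each of them there are $q-1$ ways to write $F(x)=ay^m$ with $a$ basic. Hence
\[
(q-1)^2\,\mathsf N(e)=\sum_{a\text{ basic}}\#\{(x,y)\in M(e,a)(\bF_q)\mid y\neq0\}.
\]

We first bound the terms with $j=\deg a>\delta e$. Consider the variety of tuples $(x,y,\lambda,y_1,\dots,y_{m-1})$ with $x$ primitive, $y\neq0$ and $F(x)=ay^m$, where $a$ is given by \eqref{eq:basic} and has degree $j$. If $j\geq m(m+1)\gamma e$, then
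\[
\nu(F(x))\leq\frac{de-j}m+\frac j{m+1}\leq\Big(\frac dm-\gamma\Big)e.
\]
So the dimension is at most $(\iota-\epsilon)e+1$, by Proposition~\ref{prop:charp}(2). For smaller $j$, Corollary~\ref{coro:dim}(3) bounds the dimension by
\[
1+\max\Big(\iota e+N-\frac j{m(m+1)},\ (\iota-m\gamma)e\Big).
\]
In both cases the dimension is at most $(\iota-\epsilon')e$ for a fixed $\epsilon'>0$. The complexity is $\exp(O(e))$. By \eqref{eq:power}, these terms contribute $O(q^{(\iota-\epsilon'/2)e})$ when $q$ is large.

In the same way, there are $O(q^{(\iota-\epsilon/2)e})$ primitive $x$ with $F(x)=0$. Since there are $O(q^{\delta e})$ basic forms of degree at most $\delta e$, we may drop the condition $y\neq0$ in the remaining terms. We now apply Theorem~\ref{theo:HL} and complete the sum over $a$, using that $\sigma(a)$ is bounded by Lemma~\ref{lemm:sigma}.
\end{proof}

\subsection{The leading constant}

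\subsubsection*{Positivity}
Every $\sigma(a)$ is positive by Lemma~\ref{lemm:sigma}, and every class modulo $m$ contains the degree of a basic form. So $\mathsf c_e>0$ for all $e$.

\subsubsection*{The conjecture in \cite{CLTBT}}
Put $m'=\gcd(m,d)$. Let $\mathfrak X$ be the group of characters $\chi$ of the id\`ele class group of $\bF_q(t)$ with $\chi^{m'}=1$. It is infinite when $m'>1$. For $\chi\in\mathfrak X$ we define
\begin{equation}\label{eq:tau}
\tau_p(\chi)=\int\chi_p(F(x))\,|F(x)|_p^{\frac1m-1}\,\mathrm dx.
\end{equation}
The integral is over the primitive $x\in\mathfrak o_p^N$ for which $\ord_pF(x)$ is $0$ or at least $m$, and $\mathfrak o_p^N$ has volume $1$.

\begin{theo}\label{theo:constant}
The following sum converges absolutely, and
\[
\frac1m\sum_{e\bmod m}\mathsf c_e=\frac{q^N}{m(q-1)}\sum_{\chi\in\mathfrak X}\prod_p\tau_p(\chi).
\]
\end{theo}

\begin{proof}
Since $F$ is nonsingular, the image under $F$ of the measure on primitive vectors has density
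\[
f_p(u)=q_p^{1-N}\#\{x\in\bF_p^N\setminus0\mid F(x)=\bar u\}
\]
on $\mathfrak o_p$. Moreover $\sigma_p(u)=\int_{\mathfrak o_p}f_p(uy^m)\,\mathrm dy$. The set $\{0\}\cup\mathbb Z_{\geq m}$ is the disjoint union of the progressions $j+m\mathbb Z_{\geq0}$ with $j\in\{0,m+1,\dots,2m-1\}$. Since $\chi_p$ is trivial on $m$-th powers, it follows that
\[
\tau_p(\chi)=\sum_jq_p^{-j/m}\int_{\ord_pu=j}\chi_p(u)\sigma_p(u)\,\mathrm d^\times u,
\]
where $\mathfrak o_p^\times$ has volume $1$. Multiplying over $p$ gives
\[
\prod_p\tau_p(\chi)=\sum_{A\text{ basic}}q^{-(\deg A)/m}\int_{\mathrm{div}(u)=A}\chi(u)\prod_p\sigma_p(u_p)\,\mathrm d^\times u,
\]
where $A$ runs over divisors and $u$ over id\`eles. By Lemma~\ref{lemm:sigma}, the sum over $\chi$ of the absolute values of the last integral is at most $m'\prod_p(1+m'q_p^{-4})$. So we may sum over $\chi$ first.

Summing over twists by unramified characters gives $0$ unless $m'\mid\deg A$, and it gives a factor $m'$ in that case. Suppose that $m'\mid\deg A$, and let $a$ be a form with divisor $A$. Its local trivializations make up an id\`ele which is a principal id\`ele times an $m'$-th power, so every $\chi$ is trivial on it. The restrictions of the $\chi$ to $\prod_p\mathfrak o_p^\times$ are exactly the characters which are trivial on $\bF_q^\times$ and on $m'$-th powers. Fourier inversion on this compact group gives
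\[
\sum_\chi\int_{\mathrm{div}(u)=A}\chi(u)\prod_p\sigma_p(u_p)\,\mathrm d^\times u=\frac{m'}{q-1}\sum_{\lambda\in\bF_q^\times}\sigma(\lambda a).
\]
On the other hand, a basic form $a$ appears in $\mathsf c_e$ for exactly $m'$ classes $e$ modulo $m$ if $m'\mid\deg a$, and for none otherwise. Comparing the two expressions proves the theorem.
\end{proof}

This completes the proof of Theorem~\ref{theo:intro}. To compare with \cite[Conjecture 8.3]{CLTBT}, note that $\bP^n\setminus D$ has geometric Picard group $\mathbb Z/d$. Modulo constants, its algebraic Brauer group over $\bF_q(t)$ consists of the cyclic algebras $(\chi,F/x_1^d)$ with $\chi^d=1$, and such an algebra has residue $\chi$ along $D$. The algebraic Campana Brauer group is the subgroup where this residue is killed by $m$, so modulo constants it is $\mathfrak X$. The number $\tau_p(\chi)$ is the integral of the character given by the local invariant of this algebra against the Tamagawa measure on Campana points, multiplied by the convergence factor $1-q_p^{-1}$. The remaining factor $q^n\cdot\frac1m\cdot(1-q^{-1})^{-1}$ is the normalization over $\bF_q(t)$ used in \cite{CLT}. Thus Theorem~\ref{theo:constant} gives the predicted constant.

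\end{document}
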